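\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cert}{\operatorname{cert}}
\newcommand{\iso}{\operatorname{iso}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\spl}{\operatorname{split}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\hi}{\operatorname{hi}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\cA}{\mathcal A}
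\newcommand{\cX}{\mathcal X}
\newcommand{\ty}{\widetilde y}
\title{Finding Weighted Minimum Cuts Deterministically\\
with a Near-Linear Number of Cut Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\normalsize
We show that $O(n\log^{18}(2n))$ cut queries suffice for a deterministic
algorithm to find all global minimum cuts of an $n$-vertex undirected graph
with arbitrary nonnegative real weights. This is optimal up to the
polylogarithmic factor. The best previous deterministic bound was
$\widetilde O(n^{3/2})$, even for simple graphs.

The main step uses $\widetilde O(nK)$ queries to build an explicit graph that
approximates, within a polylogarithmic factor, every cut of value at most $K$
times the minimum. We prove that $\widetilde\Omega(nK)$ queries are necessary
for this task. In particular, deterministic cut sparsification needs
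$\widetilde\Omega(n^2)$ queries. We also reduce the size of cut-query
certificates for the minimum-cut value from $O(n\log^2(2n))$ to
$O(n\log(2n))$.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is about the number of cut queries that a deterministic algorithm
needs to find a global minimum cut. The input is an undirected graph
$G=(V,w)$ on $n\geq2$ known vertices, with unknown nonnegative real weights.
The algorithm names a shore $S\subseteq V$ and is told the weight $c_G(S)$ of
the edges leaving it. Its goal is to find the least value $\lambda=\lambda(G)$
of a nontrivial cut, and a shore attaining it. Queries are the only resource
charged.

With randomness the answer is known up to logarithmic factors. Rubinstein,
Schramm, and Weinberg~\cite{RSW18} used $\widetilde O(n)$ queries for simple
graphs, and Apers et al.~\cite{AEG} brought this down to $O(n)$. For weighted
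graphs, Mukhopadhyay and Nanongkai~\cite{MN20} obtained $\widetilde O(n)$; see
also~\cite{PRW} for the sparsifier that their algorithm requires.

Deterministic algorithms have lagged by a polynomial factor. For simple
graphs, Anand, Saranurak, and Wang~\cite{ASW} achieved $\widetilde O(n^{5/3})$
queries, and Kenneth-Mordoch~\cite{KM26} achieved $\widetilde O(n^{3/2})$.
Lee~\cite{Lee26} then reached $O(n^{3/2}\log^3(2n)(\log\log(2n))^2)$ for
arbitrary weights. The known lower bounds for weighted graphs are linear in
$n$~\cite{GPRW20,LLSZ21}.

We close the polynomial gap with a deterministic algorithm that makes
$O(n\log^{18}(2n))$ cut queries. The deterministic complexity of weighted
minimum cut is therefore $\widetilde\Theta(n)$. To our knowledge, no exponent
below $3/2$ was known even for simple graphs.

Lee's algorithm first learns a tree that approximates \emph{every} cut of a
contraction of $G$ within a factor of about $\sqrt n$. It then sharpens this
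approximation until Karger's tree-packing method~\cite{Karger00} applies. The
cost of sharpening is proportional to the initial distortion, and we use that
part of Lee's work unchanged. One might hope to learn a polylogarithmic
approximation of every cut instead, but we prove that this takes
$\widetilde\Omega(n^2)$ deterministic queries. We get around the obstruction by
approximating only the small cuts. For this we develop a deterministic test
that certifies expansion against cuts below a threshold, at a cost
proportional to the threshold.

Several ideas in the construction come from work on running time. Kawarabayashi
and Thorup~\cite{KT19} brought PageRank to deterministic minimum cut, together
with clusters that a minimum cut can split only very unevenly. Li~\cite{Li21}
and Henzinger, Li, Rao, and Wang~\cite{HLRW24} built deterministic skeletons
that are accurate only on near-minimum cuts. Removing expanders repeatedly and
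replacing each by a simpler graph is the scheme of Spielman and
Teng~\cite{ST11}, used deterministically by Chuzhoy et al.~\cite{CGL}. These
algorithms read the whole graph. The new parts here are the expansion test,
and a regrouping step that keeps its threshold polylogarithmic as edges are
removed.

Lee also proved that the minimum-cut value can be certified by
$O(n\log^2(2n))$ cut queries. We improve this to $O(n\log(2n))$. We do not
determine the exact order of either complexity. Whether $O(n)$ queries
suffice remains open for both algorithms and certificates.

Sections~\ref{sec:roadmap} and~\ref{sec:other} state the results and explain
the ideas. The algorithm is analyzed in
Sections~\ref{sec:prelim}--\ref{sec:peeling}. Section~\ref{sec:cert} proves the
certificate bound, and Section~\ref{sec:lower} proves the lower bound.

\section{The near-linear algorithm: a roadmap}\label{sec:roadmap}

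A graph is \emph{explicit} if the algorithm knows all its weights. The object
that we learn is the following.

\begin{definition}[Small-cut approximator]\label{def:approx}
Let $\lambda(G)>0$ and $K,B\geq1$. An explicit nonnegative weighted graph $H$
on $V$ is a \emph{$(K,B)$-approximator} of $G$ if
\[
 c_G(S)\leq c_H(S)\ \text{ for every }S,\qquad
 c_H(S)\leq B\,c_G(S)\ \text{ whenever }c_G(S)\leq K\lambda(G).
\]
\end{definition}

\begin{theorem}[Learning the small cuts]\label{thm:approx}
Let $1\leq K\leq n$. A deterministic algorithm using $O(nK\log^{18}(2n))$ cut
queries either finds that $\lambda(G)=0$ and returns the components of the
positive support, or returns a $(K,B)$-approximator of $G$. Here
$B=O(\log^5(2n))$ is a known function of $n$.
\end{theorem}

Taking $K=1$ and passing the result to Lee's sharpening procedure gives our
main theorem.

\begin{theorem}[Near-linear deterministic minimum cut]\label{thm:main}
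For undirected graphs $G$ on $n\geq2$ vertices with arbitrary nonnegative real
weights, $\lambda(G)$ and all minimum-cut shores can be found
deterministically with
\[
 O\!\left(n\log^{18}(2n)\right)
\]
cut queries. When $\lambda(G)=0$, the shores are described by the components
of the positive support.
\end{theorem}

\subsection{Certifying expansion against small cuts}

Suppose for this overview that the graph has $N$ vertices, each of weighted
degree one. Given a threshold $\kappa$, we want either a balanced sparse cut
or a \emph{core}. A core contains most of the vertices, and a cut of value
$c\leq\kappa$ separates only $\widetilde O(c)$ of its vertices from the others.

We start random walks of expected length $t=\operatorname{polylog}(N)$ from a
set of vertices. The distribution of their endpoints can be approximated
deterministically with $\widetilde O(N)$ queries. If it is not nearly constant
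on most vertices, one of its level sets is a balanced sparse cut. We may
therefore assume that every distribution we compute is nearly constant.

Fix an unknown shore $S$ with $|S|\leq N/2$ and value $c\leq\kappa$. Call a
vertex \emph{outward} if its walk ends outside $S$ with probability at least
$1/4$. All outward vertices together send mass only $O(tc)$ into $S$. So if a
set $T$ of outward vertices spreads its mass evenly over a region $Y$, then
\[
 |S\cap Y|=O(tcN/|T|).
\]
This bound lets us recognize more outward vertices. A walk that puts half its
mass on $Y$, spread thinly enough, cannot fit that mass inside $S\cap Y$. One
computation verifies this for a whole block of about $|T|/(t\kappa)$ starting
vertices. With $O(t\kappa)$ blocks we can thus double $|T|$. After
$O(\log N)$ doublings we have $|T|=\Omega(N)$, and $Y$ is a core. The
construction never refers to $S$, so it works for all such shores at once.

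\subsection{Peeling and regrouping}

Recursing on balanced cuts gives cores that contain at least half of the edge
weight. We replace the edges inside each core by an explicit graph, add that
graph to $H$, and repeat on the remaining edges.

The difficulty is that the remaining degrees shrink while $\lambda$ does not.
Measured in units of a degree, the threshold $\kappa$ would double at every
stage. To prevent this, we join vertices into groups whose remaining degree is
about $\lambda/\operatorname{polylog}(n)$. The groups are intervals of an order
computed from the current $H$, and a small cut splits few of them. If $H$ is
too poorly connected to supply such groups, then the remaining edges must be
heavy enough to make grouping unnecessary, because $G$ has no nontrivial cut
below $\lambda$.

\section{Shorter certificates and the cost of large cuts}\label{sec:other}

A nonnegative weighted graph on $V$ is \emph{consistent} with a family of
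queries if it answers them as $G$ does. Following~\cite{Lee26}, let $\cert(G)$
be the least size of a family for which every consistent graph has minimum-cut
value $\lambda(G)$.

\begin{theorem}[Certificates with one logarithm]\label{thm:cert}
Every nonnegative weighted graph $G$ on $n\geq2$ vertices has
$\cert(G)=O(n\log(2n))$.
\end{theorem}

Lee's certificate halves a terminal set $O(\log n)$ times. At each step it
certifies the isolating cuts of the terminals with $O(\log n)$ separate flows.
We replace those flows by one multiflow, and certify it with $O(n)$ queries.

Our last result shows that the dependence on $K$ in Theorem~\ref{thm:approx} is
optimal up to logarithmic factors.

\begin{theorem}[Large cuts are expensive]\label{thm:lower}
Let $6\leq K\leq n$ and $B\geq1$. A deterministic algorithm that returns a
$(K,B)$-approximator of every connected nonnegative weighted graph on $n$
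vertices makes
\[
 \Omega\!\left(\frac{nK}{B^3\log^2(2n)}\right)
\]
queries in the worst case. This holds even if a query may ask for any linear
combination of the weights.
\end{theorem}

After scaling, a cut sparsifier of distortion $B$ is an $(n,B)$-approximator.
Deterministic sparsification with polylogarithmic distortion therefore needs
$\widetilde\Omega(n^2)$ queries, whereas $\widetilde O(n)$ randomized queries
suffice~\cite{RSW18,PRW}.

\section{Preliminaries and rounds of queries}\label{sec:prelim}

Put $L=\lceil\log_2(2n)\rceil$. For a vector $a$ and a set $X$, write
$a(X)=\sum_{v\in X}a_v$. The weight between disjoint sets $X,Y$ costs three
queries, since $2w(X,Y)=c_G(X)+c_G(Y)-c_G(X\cup Y)$.

\paragraph{Rounds.}
In a \emph{round} we choose a set $X_v\subseteq V\setminus\{v\}$ for each
vertex $v$ and learn all the values $w(v,X_v)$. This costs at most $3n$ cut
queries. A \emph{masked subgraph} $R$ of $G$ keeps the weights on a known set
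of pairs and is zero elsewhere. One round on $G$ simulates a round on $R$: we
remove the masked neighbors from each $X_v$. It also simulates a round on a
quotient of $R$: the members of a class ask about the same union of classes,
and we add their answers. Finally, rounds on vertex-disjoint induced subgraphs
can be executed together as one round.

\paragraph{Product graphs.}
For a nonnegative vector $a$ and sets $C,S$, put
\[
 \spl_a(C,S)=\min\{a(C\cap S),\,a(C\setminus S)\}.
\]
Let $\Pi(a,C)$ be the graph with weight $2a_ua_v/a(C)$ on each pair in $C$; it
is empty if $a(C)=0$. Its value on $S$ is $2a(C\cap S)a(C\setminus S)/a(C)$.
Hence, if $a$ lists the weighted degrees of a graph $R$,
\begin{equation}\label{eq:product}
 c_{R[C]}(S\cap C)\leq\spl_a(C,S)\leq c_{\Pi(a,C)}(S)\leq2\spl_a(C,S).
\end{equation}

The next lemma removes all dependence on the magnitudes of the weights. It is
a variant of the degree normalization in~\cite{Lee26}.

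\begin{lemma}[A rough start]\label{lem:start}
Let $1\leq K\leq n$. With $O(nL)$ queries one can either find that $\lambda=0$
and list the components of the positive support, or find that $\lambda>0$ and
compute a number $\Lambda_0\geq\lambda$ and a partition $\mathcal P_0$ of $V$
with the following properties. No cut of value at most $K\lambda$ splits a
part, and $\sum_{X\in\mathcal P_0}c_G(X)\leq n^6\lambda$.
\end{lemma}
\begin{proof}
Start from the singletons, and query each part when it is created. While there
are at least two parts, select a part $X$ of largest cut value. If
$c_G(X)=0$, stop. Otherwise repeatedly halve a side of the rectangle
$X\times(V\setminus X)$, keeping the half with larger average weight per pair.
After $O(L)$ queries this gives an edge of weight at least $c_G(X)/n^2$. Merge
the two parts that it joins.

If we stop early, the parts are connected and have zero cuts, so they are the
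components. Otherwise the edges found form a spanning tree. Let $\Lambda_0$ be
the least cut value of a selected part. Every tree edge weighs at least
$\Lambda_0/n^2$, so $\lambda\leq\Lambda_0\leq n^2\lambda$. Let $\mathcal P_0$
be the first partition whose selected part has value at most $n^2K\Lambda_0$.
All earlier merges used edges heavier than $K\Lambda_0\geq K\lambda$, which
gives the first property. The sum in the second is at most
$n^3K\Lambda_0\leq n^6\lambda$.
\end{proof}

For regrouping we need orders that cuts cross rarely. They come from thin
spanning trees. The sampling argument below is standard; see~\cite{AGM} for a
sharper form.

\begin{lemma}[Thin orders]\label{lem:order}
Put $\theta=480L$. Given an explicit graph $H$ on $V$ and $\Lambda>0$, one can
compute without queries a partition $\cX$ of $V$, and a linear order on each
part, such that
\begin{enumerate}[label=(\roman*)]
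\item $\sum_{X\in\cX}c_H(X)\leq|\cX|\Lambda/2$;
\item every $S\subseteq V$ separates at most $\theta c_H(S)/\Lambda$ pairs of
consecutive vertices, counted over all parts.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with one part. Split a part $X$ whenever $H[X]$ has a nontrivial cut of
value below $\Lambda/4$. There are $|\cX|-1$ splits, which proves (i).

For a final part $X$ with at least two vertices, the graph
$F=(4/\Lambda)H[X]$ has minimum cut at least $1$. Sample each pair $e$
independently with probability $\min\{1,10Lw_F(e)\}$. A cut of value $c\geq1$
contains no sampled pair with probability at most $e^{-10Lc}$. By the Chernoff
bound, it contains at least $60Lc$ sampled pairs with probability at most
$2^{-60Lc}$. For each integer $j\geq1$, at most $n^{2(j+1)}\leq n^{4j}$ cuts
have value in $[j,j+1)$~\cite{KS96}. Since
$\sum_{j\geq1}2n^{4j}(2n)^{-10j}<1$, some sample avoids all these events.

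That sample contains a spanning tree of $X$ with at most $60Lc_F(S\cap X)$
edges across each $S$. Order $X$ by a depth-first traversal of the tree. The
tree paths between consecutive vertices use each tree edge at most twice, so
$S$ separates at most $120Lc_F(S\cap X)$ consecutive pairs. Summing over the
parts proves (ii). The tree can be found by exhaustive search.
\end{proof}

\section{Diffusions and balanced cuts}\label{sec:diffusion}

A \emph{padded graph} $J=(U,w,d)$ is a nonnegative weighted graph with a known
positive integer $d_u\geq\sum_vw_{uv}$ at each vertex. We call $d(X)$ the
\emph{volume} of $X$, and put $N=d(U)$. In this section and the next,
$\bar S=U\setminus S$.

Let $P$ be the stochastic matrix with $P(u,v)=w_{uv}/d_u$ for $v\neq u$. For
$t\geq1$ and $\alpha=1/(1+t)$, the PageRank matrix is
\[
 Q=\alpha\sum_{i\geq0}(1-\alpha)^iP^i=\bigl(I+t(I-P)\bigr)^{-1}.
\]
It is stochastic and satisfies $d_uQ(u,v)=d_vQ(v,u)$. Write
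$Q(u,X)=\sum_{v\in X}Q(u,v)$. A vector $y=Qx$ obeys
\begin{equation}\label{eq:resolvent}
 d_uy_u+t\sum_vw_{uv}(y_u-y_v)=d_ux_u\qquad(u\in U).
\end{equation}

\begin{lemma}[Leakage across a cut]\label{lem:leak}
For every $S\subseteq U$,
\[
 \sum_{u\in U}d_u\,Q(u,S)\,Q(u,\bar S)\leq2t\,c_J(S).
\]
\end{lemma}
\begin{proof}
The entries of $y=Q\ind_{\bar S}$ lie in $[0,1]$. Summing
\eqref{eq:resolvent} over $u\in S$ gives
\[
 \sum_{u\in S}d_uQ(u,\bar S)=t\sum_{u\in S,\,v\in\bar S}w_{uv}(y_v-y_u)
 \leq t\,c_J(S).
\]
Add the same inequality with $S$ and $\bar S$ exchanged.
\end{proof}

We compute diffusions by the push method of Andersen, Chung, and
Lang~\cite{ACL06}. Pushing the same amount at all chosen vertices makes each
step a single round, with no rounding error.

\begin{lemma}[Computing a diffusion]\label{lem:push}
Given $x\in[0,1]^U$ and $0<\delta<1$, one can use $O(t\log(2/\delta))$ rounds
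to compute $\ty=Qx'$ exactly, for some $x'$ with $x_u<x'_u\leq x_u+\delta$ for
all $u$. In particular, $Qx\leq\ty\leq Qx+\delta\ind$.
\end{lemma}
\begin{proof}
Maintain known vectors $p,r$ and a number $\rho$ with $Qx=p+Qr$ and
$0\leq r\leq\rho\ind$. Initially $p=0$, $r=x$, and $\rho=1$. In a step, let
$X=\{u:r_u\geq\rho/2\}$. One round gives $P\ind_X$, whose entry at $u$ is
$w(u,X)/d_u$ for $u\notin X$ and $1-w(u,\bar X)/d_u$ for $u\in X$. Update
\[
 p\leftarrow p+\frac{\alpha\rho}2\ind_X,\qquad
 r\leftarrow r-\frac\rho2\ind_X+\frac{(1-\alpha)\rho}2P\ind_X,\qquad
 \rho\leftarrow\Bigl(1-\frac\alpha2\Bigr)\rho.
\]
The identity $Q=\alpha I+(1-\alpha)QP$ preserves $Qx=p+Qr$. The bounds on $r$
persist because the entries of $r-(\rho/2)\ind_X$ lie in $[0,\rho/2]$. After
$O(t\log(2/\delta))$ steps we have $\rho<\delta$. Return
$p+\delta\ind=Q(x-r+\delta\ind)$.
\end{proof}

For a positive vector $y$, let $\lo(y)$ be its least entry $a$ with
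$d(\{y\leq a\})>N/100$. Let $\hi(y)$ be its greatest entry $b$ with
$d(\{y\geq b\})>N/100$. Then
\begin{equation}\label{eq:tails}
 d(\{y<\lo(y)\})\leq N/100,\qquad d(\{y>\hi(y)\})\leq N/100.
\end{equation}
For $\eta>0$, call $y$ \emph{$\eta$-flat} if $\hi(y)\leq e^\eta\lo(y)$. The
next proof is a discrete form of the classical logarithmic estimate for
positive supersolutions~\cite{Moser61}.

\begin{lemma}[A flat diffusion or a balanced cut]\label{lem:flat}
Let $y=Qx'$ be known, where $x'$ is positive. If $y$ is not $\eta$-flat, two
rounds find a set $X$ with
\[
 d(X)>\frac N{100},\qquad d(\bar X)>\frac N{100},\qquad
 c_J(X)\leq\frac N{\eta\sqrt t}.
\]
\end{lemma}
\begin{proof}
Divide \eqref{eq:resolvent} by $y_u>0$ and sum over $u$. The right side is
positive, so
\[
 \sum_{\{u,v\}}w_{uv}\frac{(y_u-y_v)^2}{y_uy_v}\leq\frac Nt.
\]
For $a,b>0$ we have
$(a-b)^2/(ab)=4\sinh^2\bigl(\tfrac12\ln(a/b)\bigr)\geq\ln^2(a/b)$. The total
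edge weight is at most $N$, so Cauchy--Schwarz gives
\[
 \int_{\R}c_J(\{\ln y\leq s\})\,ds
 =\sum_{\{u,v\}}w_{uv}|\ln y_u-\ln y_v|\leq\frac N{\sqrt t}.
\]
The interval $[\ln\lo(y),\ln\hi(y))$ is longer than $\eta$, and each $s$ in it
gives a level set with the two volume bounds. One of these sets has the
required cut value. To find it, sort the vertices by $y$. Two rounds give the
weight from each vertex to the earlier vertices and to the later vertices.
These determine the cut value of every prefix.
\end{proof}

\section{Decomposing a graph into cores}\label{sec:cores}

Throughout this section fix an integer $\ell\geq1$ and a threshold
$\kappa\geq1$, and put
\begin{equation}\label{eq:params}
 \eta=\frac1{100\ell},\qquad t=10^{14}\ell^4,
 \qquad\text{so that}\qquad\eta\sqrt t=10^5\ell.
\end{equation}

\begin{proposition}[A balanced cut or a core]\label{prop:core}
Let $J$ be a padded graph of volume $N=2^h$, where $0\leq h\leq\ell$ is an
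integer. A deterministic algorithm with $O(\kappa t^2\ell^2)$ rounds finds one
of the following.
\begin{enumerate}[label=(\alph*)]
\item A set $X$ with $d(X),d(\bar X)>N/100$ and $c_J(X)\leq N/(10^5\ell)$.
\item A set $C$ with $d(\bar C)\leq N/100$ such that
$\spl_d(C,S)\leq64t\,c_J(S)$ for every $S$ with $c_J(S)\leq\kappa$.
\end{enumerate}
\end{proposition}

Place $d_u$ \emph{tokens} at each vertex $u$, and let $\Omega$ be the set of
all $N$ tokens. For a token $a$ at $u$, write $Q(a,\cdot)=Q(u,\cdot)$. For
$A\subseteq\Omega$, let $x_A(u)$ be the fraction of the tokens at $u$ that lie
in $A$, and put $y_A=Qx_A$. The vector $y_A$ is additive in $A$, and
$y_\Omega=\ind$. The symmetry $d_uQ(u,v)=d_vQ(v,u)$ gives
\begin{equation}\label{eq:mass}
 \sum_{v\in X}d_v\,y_A(v)=\sum_{a\in A}Q(a,X)\qquad(X\subseteq U).
\end{equation}

Put $\delta=\eta/N$. To \emph{test} $A$, apply Lemma~\ref{lem:push} to $x_A$,
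obtaining $\ty_A$ with $y_A\leq\ty_A\leq y_A+\delta\ind$. If $\ty_A$ is not
$\eta$-flat, stop and return outcome (a) by Lemma~\ref{lem:flat}. In
Sections~\ref{sec:blocks}--\ref{sec:sound} we assume that no test stops the
algorithm, and we construct outcome (b).

\subsection{Selecting blocks that spread evenly}\label{sec:blocks}

Put the tokens at the leaves of a complete binary tree. A \emph{block of level
$j$} is the set of $N/2^j$ tokens below a node of depth $j$. The
\emph{quality} of a tested block $A$ is
\[
 \mu(A)=\frac N{|A|}\,\lo(\ty_A).
\]
Let $M$ be the least power of two with $M\geq1000t\kappa$, and put
$g=\min\{h,\log_2M\}$.

Test all blocks of levels $0,\ldots,g$. Let $\cA_g$ consist of the blocks of
level $g$ with quality at least $0.9$. For $j=g,\ldots,h-1$, test both halves
of each block in $\cA_j$, and put a half of larger quality in $\cA_{j+1}$.
Define
\[
 s_j=\sum_{A\in\cA_j}|A|,\qquad
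 F_A=\{v:\lo(\ty_A)\leq\ty_A(v)\leq\hi(\ty_A)\}.
\]

\begin{lemma}[The selected blocks]\label{lem:blocks}
We have $s_g\geq N/2$. For $g\leq j\leq h$, every $A\in\cA_j$ satisfies
\begin{equation}\label{eq:even}
 d(F_A)\geq0.98N,\qquad
 0.85\frac{|A|}N\leq y_A(v)\leq1.1\frac{|A|}N\quad(v\in F_A).
\end{equation}
If $j<h$, then also $s_{j+1}\geq M|A|/4$.
\end{lemma}
\begin{proof}
For a tested block $A$, \eqref{eq:tails} and \eqref{eq:mass} give
\[
 0.99N\lo(\ty_A)\leq\sum_vd_v\ty_A(v)\leq|A|+\delta N\leq1.01|A|.
\]
Thus $\mu(A)\leq1.03$. Suppose the halves $A_1,A_2$ of $A$ are also tested. By
\eqref{eq:tails}, some vertex $v$ has $\ty_A(v)\geq\lo(\ty_A)$ and
$\ty_{A_i}(v)\leq\hi(\ty_{A_i})$ for both $i$. Additivity and flatness give
\[
 \lo(\ty_A)\leq y_{A_1}(v)+y_{A_2}(v)+\delta
 \leq e^\eta\bigl(\lo(\ty_{A_1})+\lo(\ty_{A_2})\bigr)+\delta.
\]
Multiply by $N/|A|$ and use $1.03(e^\eta-1)\leq2\eta$ to obtain
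\begin{equation}\label{eq:halves}
 \frac{\mu(A_1)+\mu(A_2)}2\geq\mu(A)-3\eta.
\end{equation}

Since $\mu(\Omega)\geq1$ and $3\eta\ell=0.03$, the blocks of level $g$ have
average quality at least $0.97$. This exceeds $(0.9+1.03)/2$, so at least half
of them lie in $\cA_g$. Hence $s_g\geq N/2$. By \eqref{eq:halves} again, every
selected block has quality at least $0.87$. On $F_A$, the value $Ny_A(v)/|A|$
therefore lies between $0.87-\eta$ and $1.03e^\eta$. Together with
\eqref{eq:tails}, this proves \eqref{eq:even}.

If $g\leq j<h$, then $2^g=M$. So $\cA_{j+1}$ has $|\cA_g|\geq M/2$ blocks, each
of size $|A|/2$.
\end{proof}

\subsection{From small blocks to large blocks}\label{sec:grow}

Put $Y_{h+1}=U$. For $j=h,h-1,\ldots,g$, perform two steps.
\begin{enumerate}
\item For each $A\in\cA_j$, put $Z_A=F_A\cap Y_{j+1}$. Apply
Lemma~\ref{lem:push} to $\ind_{Z_A}$, obtaining upper estimates of all the
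values $Q(u,Z_A)$ with error at most $\delta$. \emph{Accept} a token $a\in A$
if the estimate at its vertex is at least $1/2$.
\item Let $T_j$ be the set of tokens accepted at this level. Test $T_j$, and
put
\[
 Y_j=\{v:\ty_{T_j}(v)\geq\lo(\ty_{T_j})\}.
\]
\end{enumerate}
Return $C=Y_g$. By \eqref{eq:tails}, every $Y_j$ has volume at least $0.99N$.
An accepted token $a\in A$ has $Q(a,Z_A)\geq0.49$, and any other token of $A$
has $Q(a,Z_A)<1/2$.

\begin{lemma}[Accepted tokens cover the next region]\label{lem:cover}
For $g\leq j\leq h$ and $v\in Y_j$, we have $y_{T_j}(v)\geq s_j/(4N)$.
\end{lemma}
\begin{proof}
Let $A\in\cA_j$. Since $d(Z_A)\geq0.97N$, \eqref{eq:mass} and \eqref{eq:even}
give $\sum_{a\in A}Q(a,Z_A)\geq0.8|A|$. The tokens that are not accepted
contribute at most $|A|/2$, so the accepted ones contribute at least $0.3|A|$.
Put
\[
 f(v)=\sum_{A\in\cA_j:\,v\in Z_A}y_{A\cap T_j}(v).
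\]
Then $\sum_vd_vf(v)\geq0.3s_j$ and $f\leq y_{T_j}\leq\ty_{T_j}$. Also
$f\leq1.1s_j/N$ everywhere, by \eqref{eq:even}. We use the last bound on the
set where $\ty_{T_j}>\hi(\ty_{T_j})$, which has volume at most $N/100$. This
gives
\[
 0.3s_j\leq N\hi(\ty_{T_j})+0.011s_j.
\]
By flatness, $\lo(\ty_{T_j})\geq0.289e^{-\eta}s_j/N\geq0.28s_j/N$. Subtracting
$\delta\leq0.01s_j/N$ proves the lemma.
\end{proof}

The constants in this lemma do not depend on $j$. Each test of $T_j$ restores
the bound $d(Y_j)\geq0.99N$, so losses do not accumulate across levels.

\subsection{The last region is a core}\label{sec:sound}

\begin{lemma}[A small cut avoids most of each region]\label{lem:sound}
Suppose $d(S)\leq N/2$ and $c_J(S)\leq\kappa$. Then
\begin{equation}\label{eq:sound}
 d(S\cap Y_j)\leq\frac{32tN}{s_j}\,c_J(S)\qquad(g\leq j\leq h).
\end{equation}
\end{lemma}
\begin{proof}
We use downward induction on $j$. We first show that
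\begin{equation}\label{eq:outward}
 Q(a,\bar S)\geq1/4\qquad(a\in T_j).
\end{equation}
Let $A\in\cA_j$ contain $a$. If $j=h$, then $A=\{a\}$ and
$d(F_A\setminus S)\geq0.48N$. So \eqref{eq:mass} and \eqref{eq:even} give
$Q(a,\bar S)\geq0.85\cdot0.48>1/4$. If $j<h$, then \eqref{eq:mass},
Lemma~\ref{lem:blocks}, and \eqref{eq:sound} at level $j+1$ give
\[
 Q(a,S\cap Z_A)\leq\sum_{v\in S\cap Z_A}d_vy_A(v)
 \leq1.1\frac{|A|}N\cdot\frac{32tN\kappa}{s_{j+1}}
 \leq\frac{141t\kappa}M<0.15.
\]
Since $a$ was accepted, $Q(a,\bar S)\geq0.49-0.15>1/4$. This proves
\eqref{eq:outward}.

Now Lemma~\ref{lem:cover}, \eqref{eq:mass}, \eqref{eq:outward}, and
Lemma~\ref{lem:leak} give
\[
 \frac{s_j}{4N}\,d(S\cap Y_j)\leq\sum_{a\in T_j}Q(a,S)
 \leq4\sum_{a\in\Omega}Q(a,S)Q(a,\bar S)\leq8t\,c_J(S),
\]
which is \eqref{eq:sound} at level $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
If a test stops the algorithm, we have outcome (a). Otherwise let
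$c_J(S)\leq\kappa$, and apply Lemma~\ref{lem:sound} with $j=g$ to a side of the
cut with volume at most $N/2$. Since $s_g\geq N/2$, that side meets $C=Y_g$ in
volume at most $64t\,c_J(S)$. This is outcome (b).

The algorithm calls Lemma~\ref{lem:push} fewer than $2M$ times for the blocks
of levels $0,\ldots,g$, and $O(M)$ further times at each level. Each call takes
$O(t\ell)$ rounds, and $M=O(t\kappa)$. The total is $O(\kappa t^2\ell^2)$.
\end{proof}

\subsection{Recursing on balanced cuts}

\begin{theorem}[Core decomposition]\label{thm:decomposition}
Let $J$ be a padded graph of volume $N\leq2^\ell$. A deterministic algorithm
with $O(\kappa t^2\ell^3)$ rounds finds a family $\mathcal C$ of disjoint
vertex sets, called cores, such that
\begin{enumerate}[label=(\roman*)]
\item the vertices outside the cores have volume at most $N/50$;
\item the edges not contained in a core have total weight at most $N/40$;
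\item $\sum_{C\in\mathcal C}\spl_d(C,S)\leq64t\,c_J(S)$ whenever
$c_J(S)\leq\kappa$.
\end{enumerate}
\end{theorem}
\begin{proof}
Begin with the single piece $U$. To process a piece $X$, choose integers
$d'_u\in[d_u,2d_u]$, for $u\in X$, whose sum is the least power of two that is
at least $d(X)$. Apply Proposition~\ref{prop:core} to $J[X]$ with these
volumes. In outcome (a), split $X$ into two pieces for the next generation. In
outcome (b), the piece is final, and we add its set $C$ to $\mathcal C$. The
pieces of a generation are disjoint, so they share their rounds.

Each side of a split has $d'$-volume above $d(X)/100$, and hence $d$-volume
above $d(X)/200$. Every piece has volume at least $1$. There are therefore at
most $1+200\ln N\leq200\ell$ generations, which gives the bound on rounds.

A final piece $X$ has $d$-volume at most $2d(X)/100$ outside its core, proving
(i). The splits in one generation cut weight at most $2N/(10^5\ell)$, so all
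splits together cut at most $N/250$. Every other edge counted in (ii) has an
endpoint outside the cores. These edges weigh at most $N/50$, proving (ii).

Finally, if $c_J(S)\leq\kappa$, then $c_{J[X]}(S\cap X)\leq\kappa$ in each
final piece $X$. Its core satisfies
$\spl_d(C,S)\leq\spl_{d'}(C,S)\leq64t\,c_{J[X]}(S\cap X)$. Summing over the
disjoint final pieces proves (iii).
\end{proof}

\section{Learning a small-cut approximator}\label{sec:peeling}

Apply Lemma~\ref{lem:start}, and assume that $\lambda>0$. Call a shore
\emph{small} if $c_G(S)\leq K\lambda$. Take $\theta=480L$ as in
Lemma~\ref{lem:order}, and put
\[
 \ell=c_0L,\qquad t=10^{14}\ell^4,\qquad B=2000tL,\qquad\kappa=2K\theta B.
\]
Here $c_0$ is an absolute integer constant large enough that
\begin{equation}\label{eq:ell}
 4\theta Bn^6\leq2^\ell\qquad\text{for all }n\geq2.
\end{equation}
Such a constant exists because the left side is $O(c_0^4\,2^{12L})$.

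We maintain an explicit graph $H$, a masked subgraph $R$ of $G$ with weighted
degrees $r_v$, and a number $\Lambda\geq\lambda$. After $i$ stages they will
satisfy
\begin{align}
 c_G(S)&\leq c_H(S)+c_R(S)&&\text{for every }S,\label{eq:dominate}\\
 c_H(S)&\leq300\,t\,i\,c_G(S)&&\text{for every small }S,\label{eq:small}\\
 r(V)&\leq2^{-i}n^6\lambda.\label{eq:volume}
\end{align}
Initially $\Lambda=\Lambda_0$, and $R$ keeps the pairs that join different
parts of $\mathcal P_0$. We set $H=\sum_{X\in\mathcal P_0}\Pi(a,X)$, where $a$
lists the weighted degrees of $G$. The three conditions hold with $i=0$, by
\eqref{eq:product} and Lemma~\ref{lem:start}.

\subsection{Halving the remaining weight}

\begin{lemma}[One peeling stage]\label{lem:stage}
Suppose $\Lambda\geq\lambda$ and \eqref{eq:dominate}--\eqref{eq:volume} hold
for some $i<6L$. With $O(\kappa t^2\ell^3)$ rounds one can update $H,R,\Lambda$
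so that these conditions hold for $i+1$.
\end{lemma}
\begin{proof}
Learn the degrees $r_v$ in one round. Throughout the proof, $H$, $R$, and $r$
denote their values at the start of the stage.

\emph{Choosing the scale.}
Apply Lemma~\ref{lem:order} to $H$ and $\Lambda$. Suppose $|\cX|\geq2$ and
$r(V)<|\cX|\Lambda/4$. Each part is then a nontrivial shore, so
\eqref{eq:dominate} gives
\[
 |\cX|\lambda\leq\sum_{X\in\cX}c_G(X)\leq\frac{|\cX|\Lambda}2+r(V)
 <\frac34|\cX|\Lambda.
\]
In this case replace $\Lambda$ by $3\Lambda/4$ and apply the lemma again. This
loop makes no queries. It ends because it preserves $\Lambda\geq\lambda>0$. At
its end,
\begin{equation}\label{eq:parts}
 |\cX|=1\qquad\text{or}\qquad|\cX|\leq4r(V)/\Lambda.
\end{equation}

\emph{Forming groups.}
Put $\tau=\Lambda/(\theta B)$. Scan each part in order and cut it into
intervals, called \emph{groups}. Start a new group whenever adding the next
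vertex would leave the current group with total degree above $\tau$. Every
group $W$ is then a singleton or has $r(W)\leq\tau$. Two successive groups in a
part have total degree above $\tau$, so there are at most $2r(V)/\tau+|\cX|$
groups.

Let $J$ be the quotient of $R$ by the groups, with all weights divided by
$\tau$. The volumes $d_W=\max\{1,\lceil r(W)/\tau\rceil\}$ make $J$ a padded
graph of volume $N\leq3r(V)/\tau+|\cX|$. If $|\cX|=1$ and $r(V)<\tau$, there is
one group and $N=1$. In all other cases \eqref{eq:parts} gives
$|\cX|\leq r(V)/\tau$. Thus
\begin{equation}\label{eq:padding}
 N=1\qquad\text{or}\qquad N\leq4r(V)/\tau.
\end{equation}
By \eqref{eq:ell}, \eqref{eq:volume}, and $\Lambda\geq\lambda$, we have
$N\leq2^\ell$.

\emph{The update.}
Apply Theorem~\ref{thm:decomposition} to $J$, and view each core as a subset of
$V$. For each core $C$, add $\Pi(r,C)$ to $H$ and mask all pairs inside $C$
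from $R$. By \eqref{eq:product}, this preserves \eqref{eq:dominate}.

If $N=1$, part (i) of the theorem puts the only group in a core, and no edge
remains. Otherwise each remaining edge either lies inside a group outside the
cores or is counted in part (ii). So the new sum of degrees is at most
\[
 \tau\Bigl(\frac N{50}+\frac{2N}{40}\Bigr)\leq0.28\,r(V),
\]
by \eqref{eq:padding}. This proves \eqref{eq:volume} for $i+1$.

\emph{The increase on a small cut.}
Fix a small shore $S$, and let $\widehat S$ be the union of the groups
contained in $S$. By \eqref{eq:small}, $c_H(S)\leq Bc_G(S)$. A group split by
$S$ has total degree at most $\tau$, and contains a consecutive pair that $S$
separates. Lemma~\ref{lem:order} therefore gives
\begin{equation}\label{eq:rounding}
 r(S\setminus\widehat S)\leq\tau\,\frac{\theta c_H(S)}\Lambda\leq c_G(S).
\end{equation}
It follows that
$c_R(\widehat S)\leq c_R(S)+r(S\setminus\widehat S)\leq2c_G(S)$. As a shore of
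$J$, the set $\widehat S$ thus has value at most
$2c_G(S)/\tau\leq2K\Lambda/\tau=\kappa$. Part (iii) of the theorem, with
$r(W)\leq\tau d_W$, yields
\[
 \sum_{C\in\mathcal C}\spl_r(C,\widehat S)\leq128t\,c_G(S).
\]
Replacing $\widehat S$ by $S$ increases the left side by at most
$r(S\setminus\widehat S)\leq c_G(S)$. By \eqref{eq:product}, the update
increases $c_H(S)$ by at most $2(128t+1)c_G(S)\leq300t\,c_G(S)$. This proves
\eqref{eq:small} for $i+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Run $6L$ stages. By \eqref{eq:volume}, the remaining degrees satisfy
$r(V)\leq\lambda$. Learn them, and return $H+\Pi(r,V)$. By \eqref{eq:product}
and \eqref{eq:dominate}, this graph dominates $G$ on every cut. The last
product graph adds at most $r(V)\leq c_G(S)$ to a nontrivial cut $S$. A small
shore therefore has value at most $(1800tL+1)c_G(S)\leq Bc_G(S)$.

We have $t=O(L^4)$, $B=O(L^5)$, and $\kappa=O(KL^6)$. The number of rounds is
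\[
 O(L\cdot\kappa t^2\ell^3)=O(L\cdot KL^6\cdot L^8\cdot L^3)=O(KL^{18}),
\]
and each round costs at most $3n$ cut queries.
\end{proof}

\subsection{From the approximator to all minimum cuts}

A \emph{hierarchy} $T$ is a rooted tree with at most $2n+1$ nodes in which
every vertex of $V$ is a leaf. Given a graph $F$ on $V$, assign each tree edge
the capacity $c_F(X)$, where $X$ is the set of vertices of $V$ below it. Let
$\rep_T^F(S)$ be the least capacity of a cut of $T$ that separates $S$ from
$V\setminus S$. We use three deterministic results, in the form given by Lee.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item For every explicit graph $F$ on $V$, one can compute a hierarchy $T$ with
$\rep_T^F(S)\leq a\,c_F(S)$ for all $S$, where
$a=O(\log(2n)\log\log(2n))$ is known. This is due to R\"acke and
Shah~\cite{RS14}; see \cite[Lemma~28]{Lee26}.
\item Suppose $\lambda>0$, and we are given $T$ and $B'\geq1$ with
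$\rep_T^G(S^*)\leq B'\lambda$ for every minimum cut $S^*$. Then
$O(nB'\log^3(2n)(\log\log(2n))^2)$ cut queries construct a \emph{weak
skeleton}: an explicit graph $H'$ on $V$ with $\lambda(H')\geq\lambda$ and
$c_{H'}(S^*)\leq\frac54\lambda$ for every minimum cut $S^*$
\cite[Theorem~31]{Lee26}.
\item Given a weak skeleton, $O(n\log^2(2n))$ cut queries determine $\lambda$
and all minimum cuts \cite[Lemma~17 and Theorems~19 and~52]{Lee26}. This
builds on~\cite{Karger00,MN20,GMW}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:approx} with $K=1$. If $\lambda=0$, the minimum-cut
shores are the nontrivial unions of the returned components. Otherwise apply
(F1) to the approximator $H$, obtaining $T$. Since $c_G\leq c_H$ on all sets,
every minimum cut $S^*$ satisfies
\[
 \rep_T^G(S^*)\leq\rep_T^H(S^*)\leq a\,c_H(S^*)\leq aB\lambda.
\]
Apply (F2) with $B'=aB$, and then (F3). Since $B=O(L^5)$, these two steps take
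$O(nL^{10})$ queries. The total is $O(nL^{18})$.
\end{proof}

\begin{remark}[Where the logarithms come from]
The walk length $t=\Theta(L^4)$ is paid three times. It enters the cost of a
diffusion, the number of blocks, and the threshold $\kappa$ through the
distortion $B$. This accounts for twelve of the eighteen logarithms. We have no
reason to think that the exponent is tight.
\end{remark}

\section{Certifying isolating cuts with one multiflow}\label{sec:cert}

Fix a terminal set $U\subseteq V$ with $|U|\geq2$. For $v\in U$, let
$\iso_G(v)$ be the least value of a shore $S$ with $S\cap U=\{v\}$.

A \emph{$U$-path} is a simple path in the complete graph on $V$ that meets $U$
exactly in its two distinct ends. A \emph{multiflow} gives each $U$-path $P$ a
value $f_P\geq0$, so that the \emph{loads} $g_e=\sum_{P\ni e}f_P$ satisfy
$g\leq w$. The theorem of Lov\'asz and Cherkassky~\cite{Lov76,Che77} says that
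in a multiflow of maximum total value, the paths ending at $v$ have total value
$\iso_G(v)$ for every $v\in U$. It is usually stated for integer capacities;
scaling and compactness extend it to real capacities.

\begin{lemma}[A linear certificate for all isolating cuts]\label{lem:iso}
There are at most $18n$ cut queries such that every consistent graph $G'$
satisfies $\iso_{G'}(v)\geq\iso_G(v)$ for all $v\in U$.
\end{lemma}
\begin{proof}
We describe a maximum multiflow by at most $3n$ linear equations in its loads.
The regions used for this come from the duality for minimum-cost multiflows, as
in Karzanov~\cite{Karzanov94}.

\emph{Regions.}
The multiflows form a polytope. So for a large enough $p>0$, a vertex $f$ of
this polytope that maximizes $\sum_Pf_P(p-|P|)$ is a maximum multiflow. Here
$|P|$ counts edges. Linear programming duality gives lengths
$1+\gamma_e\geq1$ on the pairs under which every $U$-path has length at least
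$p$, with equality when $f_P>0$. Distinct terminals are thus at distance at
least $p$, and every path used by $f$ is a shortest path.

Let the \emph{region} $V_v$ consist of the vertices at distance less than $p/2$
from the terminal $v$. The regions are disjoint. Let $V_*$ be the set of
vertices in no region. Consider a used path from $u$ to $v$. Its vertices
before the midpoint lie in $V_u$, at increasing distances from $u$. The
symmetric statement holds after the midpoint. A vertex exactly at the midpoint
lies in $V_*$, since otherwise some terminal would be at distance less than $p$
from both $u$ and $v$.

\emph{Equations.}
For $x\in V_v$, let $\In(x)$ consist of the pairs from $x$ to vertices closer
to $v$, and $\Out(x)$ of the pairs from $x$ to vertices farther from $v$. In
particular, $\Out(x)$ contains every pair from $x$ to $V\setminus V_v$. The
loads of $f$ satisfy
\begin{equation}\label{eq:conserve}
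 g(\Out(x))-g(\In(x))=
 \begin{cases}\iso_G(v)&x=v,\\0&x\in V_v\setminus\{v\}.\end{cases}
\end{equation}
Now let $x\in V_*$. Each used path through $x$ joins it to two different
regions, so no region receives more than half of the load at $x$. Start with
each region in its own class. While there are at least four classes, merge the
two that receive the least load from $x$. No class ever receives more than
half. We end with three unions of regions $W_{x,1},W_{x,2},W_{x,3}$, one of
which may be empty, and numbers $b_{x,i}$ such that
\begin{equation}\label{eq:classes}
 g(x,W_{x,i})=b_{x,i}\qquad(x\in V_*,\ i=1,2,3).
\end{equation}
Each $b_{x,i}$ is at most the sum of the other two.

\emph{Every solution gives the required flows.}
Suppose $g'$ satisfies \eqref{eq:conserve} and \eqref{eq:classes}, and
$0\leq g'\leq w_{G'}$. For $x\in V_u$, put $e(x)=g'(x,V\setminus V_u)$. By
\eqref{eq:conserve}, the loads on pairs inside $V_u$ that lead away from $u$
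form a flow that delivers $e(x)$ from $u$ to each $x\in V_u$. These amounts sum
to $\iso_G(u)$. By path decomposition, any smaller amounts can also be routed
inside $V_u$, in either direction.

Fix a terminal $v$. Route $e(x)$ from $v$ to each $x\in V_v$, and send $g'_e$
outward along each pair $e$ leaving $V_v$. A vertex $x\in V_*$ receives at most
$b_{x,i}$, where $V_v\subseteq W_{x,i}$. It can forward this amount to its
other two classes within the loads $g'$. Each vertex $x$ of another region
$V_u$ has now received at most $e(x)$, which we route back to $u$. No pair is
used in two of these steps. We obtain a flow of value $\iso_G(v)$ from $v$ to
$U\setminus\{v\}$ in $G'$, so $\iso_{G'}(v)\geq\iso_G(v)$.

\emph{The queries.}
The solutions of \eqref{eq:conserve} and \eqref{eq:classes} with
$0\leq g\leq w$ form a nonempty polytope. Let $g$ now be one of its vertices.
There are at most $3n$ equations, so the set $E_0=\{e:0<g_e<w_e\}$ has at most
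$3n$ pairs. Put $E_1=\{e:g_e=w_e>0\}$. Query the weight of each pair in $E_0$.
The equations mention at most $3n$ sets of pairs; for each, query the total
weight of its pairs in $E_1$. Each of these at most $6n$ quantities has the
form $w(x,X)$ and costs three cut queries.

In a consistent graph $G'$, take $g'=g$ on $E_0$, $g'=w_{G'}$ on $E_1$, and
$g'=0$ elsewhere. Then $0\leq g'\leq w_{G'}$, and $g'$ satisfies the same
equations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Query one minimum cut. This suffices if $\lambda=0$. For $\lambda>0$ we use
Lee's halving lemma \cite[Lemma~13]{Lee26}. It states that each $U\subseteq V$
with $|U|\geq2$ has a nonempty subset $U'$ with $|U'|\leq|U|/2$ for which
$O(n)$ cut queries force, in every consistent graph $G'$,
\begin{equation}\label{eq:halving}
 c_{G'}(S)\geq\frac\lambda2|S\cap U|\qquad\text{whenever }S\cap U'=\varnothing.
\end{equation}
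Iterate this from $U_0=V$ until a singleton $U_k$ remains, so that
$k\leq\log_2n$. Include also the queries of Lemma~\ref{lem:iso} for
$U_0,\ldots,U_{k-1}$. The total is $O(nL)$.

Let $G'$ be consistent. Given a nontrivial cut, let $S$ be its side that misses
$U_k$, and let $i<k$ be the largest index with $S\cap U_i\neq\varnothing$. If
$|S\cap U_i|=1$, then $c_{G'}(S)\geq\lambda$ by Lemma~\ref{lem:iso}. Otherwise
$c_{G'}(S)\geq\lambda$ by \eqref{eq:halving}. The queried minimum cut shows
that $\lambda(G')\leq\lambda$.
\end{proof}

\section{A lower bound for deterministic sparsification}\label{sec:lower}

We color the vertices at random, and move almost all the weight of the
bichromatic edges onto the monochromatic ones. A small correction then hides
the change from the queries.

\begin{lemma}[An invisible perturbation]\label{lem:invisible}
Let $E$ be a set of pairs of $V$, fix $q$ linear forms on $\R^E$, and let
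$0<\varepsilon<1$. There is a set $F\subseteq E$ with
$|F|\leq q(16L/\varepsilon)^2$ such that the following holds with probability
greater than $2/3$ for uniform $x\in\{-1,1\}^V$. Some $\Delta\in\R^E$ is
annihilated by all the forms and satisfies
\[
 |\Delta_{uv}-x_ux_v|\leq\varepsilon/2\quad(uv\in E\setminus F),\qquad
 |\Delta_{uv}|\leq\varepsilon/2\quad(uv\in F).
\]
\end{lemma}
\begin{proof}
Write $\chi_{uv}=x_ux_v$. We may assume that the forms are independent. Let
$\phi_e\in\R^q$ list their coefficients at $e$. For a pair with $\phi_e=0$, set
$\Delta_e=\chi_e$ and omit it from the sums below. The remaining vectors span
$\R^q$. Lewis's theorem~\cite{Lewis78} (see also~\cite{CP15}) gives weights
$\omega_e>0$ with
\[
 \omega_e^2=\phi_e^{\mathsf T}\Sigma^{-1}\phi_e,\qquad
 \Sigma=\sum_e\omega_e^{-1}\phi_e\phi_e^{\mathsf T},\qquad\sum_e\omega_e=q.
\]
Put $\sigma=(\varepsilon/(16L))^2$ and $F=\{e:\omega_e>\sigma\}$, so that
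$|F|\leq q/\sigma$. Define
\[
 \zeta_e=\omega_e^{-1}\phi_e^{\mathsf T}\Sigma^{-1}\sum_{f\notin F}\chi_f\phi_f,
 \qquad\Delta_e=\chi_e\ind[e\notin F]-\zeta_e.
\]
Then $\sum_e\zeta_e\phi_e=\sum_{f\notin F}\chi_f\phi_f$, so the forms
annihilate $\Delta$.

The random variables $\chi_f$ are orthonormal, and
$\sum_{f\notin F}\phi_f\phi_f^{\mathsf T}\preceq\sigma\Sigma$. Hence
\[
 \mathbb E\,\zeta_e^2\leq
 \sigma\omega_e^{-2}\phi_e^{\mathsf T}\Sigma^{-1}\phi_e=\sigma.
\]
Each $\zeta_e$ is a polynomial of degree two in $x$, so hypercontractivity
gives $\|\zeta_e\|_p\leq(p-1)\|\zeta_e\|_2$ for $p\geq2$
\cite[Theorem~9.21]{OD14}. With $p=2L$ this norm is at most $\varepsilon/8$. By
Markov's inequality, $|\zeta_e|>\varepsilon/2$ has probability at most
$4^{-2L}\leq(2n)^{-4}$. A union bound over the pairs finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $k=\lfloor K/6\rfloor$ and $\varepsilon=1/(4B)$. Let $G$ consist of
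$\lfloor(n-1)/k\rfloor$ unit-weight cliques on $k+1$ vertices that share one
vertex $o$ and are otherwise disjoint. Join each leftover vertex to $o$ by an
edge of weight $k$. Then $\lambda(G)=k$, and the set $E$ of clique edges has
size $m\geq(n-1)K/24$.

Suppose the algorithm makes $q\leq\varepsilon^3m/(1024L^2)$ queries on $G$ and
returns $H$. Apply Lemma~\ref{lem:invisible} to these queries, restricted to
$E$. Then $|F|\leq\varepsilon m/4$. The number $b$ of edges $uv\in E$ with
$x_u\neq x_v$ has mean $m/2$ and is at most $m$. So $b\geq m/4$ with
probability at least $1/3$. Fix $x$ for which both this and the conclusion of
the lemma hold.

Obtain $G'$ by giving each $e\in E$ the weight
$1+(1-\varepsilon)\Delta_e\geq\varepsilon/2$. Then
$\lambda(G')\geq\varepsilon k/2$. The algorithm receives the same answers on
$G'$, so it again returns $H$.

Let $S_i$ be the set of vertices of the $i$th clique whose sign differs from
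that of $o$. Then $\sum_ic_G(S_i)=b$. In $G'$, a bichromatic edge of
$E\setminus F$ weighs at most $3\varepsilon/2$, and an edge of $F$ weighs at
most $3/2$. Thus
\[
 \sum_ic_{G'}(S_i)\leq\tfrac32\varepsilon b+\tfrac38\varepsilon m
 \leq3\varepsilon b.
\]
Some nonempty $S=S_i$ therefore has
\[
 c_{G'}(S)\leq3\varepsilon\,c_G(S)\leq3\varepsilon k^2\leq K\lambda(G').
\]
Since $H$ is an approximator of both graphs,
\[
 0<c_G(S)\leq c_H(S)\leq B\,c_{G'}(S)\leq\tfrac34c_G(S),
\]
a contradiction. Hence $q>\varepsilon^3m/(1024L^2)=\Omega(nK/(B^3L^2))$.
\end{proof}

\section*{Statement on AI use}

The results and text of this paper were produced by Claude, an AI system. The
new proofs have not been formalized in a proof assistant.

\newcommand{\etalchar}[1]{$^{#1}$}
\end{document}
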